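\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}
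\newcommand{\Mg}{\mathcal{M}_g}

\title{The $p$-curvature conjecture and curves with large monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A complex curve $C$ of genus $g$ spreads out to a family over $\Qbar$, whose monodromy is a subgroup of the mapping class group. We prove the Grothendieck--Katz $p$-curvature conjecture on $C$ in every rank $r\le\sqrt{2g-5}$ when this subgroup has finite index. Infinitely many primes suffice, and the moduli of $C$ may have transcendence degree one. We also treat curves whose moduli have transcendence degree at least $2g$, and show that this threshold is sharp.
\end{abstract}

\tableofcontents

\section{Introduction}

A flat connection on a complex variety is defined over a finitely generated ring, so it can be reduced modulo almost every prime $p$. The reduction has a full set of solutions exactly when its $p$-curvature is zero.

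\begin{Conjecture}[Grothendieck--Katz]\label{conj}
A flat connection on a smooth complex variety whose $p$-curvature vanishes for almost all $p$ has finite monodromy.
\end{Conjecture}

The conjecture is known for Gauss--Manin connections \cite{Katz72} and for solvable monodromy \cite{Chud,Andre,Bost}. Shankar \cite{Shankar} considered a generic curve of genus $g$, that is, one with $3g-3$ algebraically independent moduli. He showed that the hypothesis forces every simple closed loop to have finite monodromy. Patel, Shankar and Whang \cite{PSW} deduced the conjecture in rank two on generic curves. In arbitrary rank, simple loops do not detect finiteness \cite{KS}.

Landesman and Litt \cite{LL} proved that a representation of rank less than $\sqrt{g+1}$ with finite mapping class group orbit has finite image. To apply this to the conjecture one needs the connection to be isomonodromic. That is conjectured in \cite[Conjecture 1.3.2]{LawL}, and it is proved in \cite{PSW} assuming a semisimplicity conjecture.

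Let $C$ be a smooth projective complex curve of genus $g\ge2$. It is the generic fiber of a family over a smooth $\Qbar$-variety $B$. Write $\Gamma_C$ for the image of $\pi_1(B(\C))$ in the mapping class group $\Mod_g$. It is well defined up to conjugacy and commensurability. Our main theorem is the following.

\begin{Theorem}\label{main}
Suppose that $\Gamma_C$ has finite index in $\Mod_g$. Let $(V,\nabla)$ be a vector bundle with connection on $C$ of rank $r$, where $r^2\le 2g-5$. If its $p$-curvature vanishes for infinitely many $p$, then it has finite monodromy.
\end{Theorem}

Generic curves satisfy the hypothesis. In this range of ranks we therefore obtain finiteness of the whole monodromy group, from fewer primes than in \cite{Shankar}. The hypothesis is also much weaker than genericity, since one transcendental parameter can be enough.

\begin{Theorem}\label{plane}
Let $F,G\in\Qbar[x,y,z]$ span a Lefschetz pencil of plane curves of degree $m\ge5$, and let $t\in\C$ be transcendental. On the curve $F+tG=0$, every connection of rank at most $m-3$ whose $p$-curvature vanishes for infinitely many $p$ has finite monodromy.
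\end{Theorem}

Both results are cases of a more general one. By a \emph{family} we mean a family of smooth projective genus $g$ curves over a smooth connected quasi-projective complex variety. It \emph{has $d$ moduli} if its image in $\Mg$ has dimension $d$.

\begin{definition}
A subgroup of $\Mod_g$ is $r$-large if it contains the monodromy group of a family with at least $\max\{2g,\ g+r^2+2\}$ moduli.
\end{definition}

This property passes to subgroups of finite index, by taking \'etale covers.

\begin{Theorem}\label{general}
Suppose that $\Gamma_C$ is $r$-large. Then every connection of rank at most $r$ on $C$ whose $p$-curvature vanishes for infinitely many $p$ has finite monodromy. In particular, this holds if $r^2\le g-2$ and the field of moduli of $C$ has transcendence degree at least $2g$.
\end{Theorem}

With $2g-1$ in place of $2g$ the theorem is false, and its version for almost all primes would imply all of Conjecture \ref{conj}; see Proposition \ref{sharp}. We do not prove the conjecture in all ranks on any fixed curve, and our results say nothing about curves defined over $\Qbar$.

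The heart of the proof is a semisimplicity statement. Take a non-split extension of connections with vanishing $p$-curvature on a one-parameter family. Its Frobenius descent lives over a cover of the base of degree $p$, while its Chern numbers are small compared with $p$. We turn it into a stable parabolic bundle with weights of size $1/n$. The duality theorem of \cite{BDPP} then produces similar bundles in characteristic zero. Their unitary monodromy moves by $O(1/n)$ along loops in the base, whereas their holomorphic sections have periods of size $1/\sqrt n$. As $n\to\infty$ we obtain a probability measure on small subspaces of the cohomology of unitary local systems, invariant under the monodromy of the family.

The existence of such a measure depends only on the monodromy group. We may therefore rule it out by Hodge theory on a different family, with many more moduli.

In \S2 we state two technical theorems and deduce Theorem \ref{general}. The first is proved in \S\S3--4 and the second in \S5. In \S6 we prove Theorems \ref{main} and \ref{plane} and discuss sharpness.

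\section{Statement of the main technical results}

\subsection{$p$-curvature}

A vector bundle with connection will simply be called a connection. A connection on $C$ is defined over a subring $A\subset\C$ which is smooth, with geometrically connected fibers, over $\cO_k[1/N]$ for some number field $k$. We say that its $p$-curvature \emph{vanishes for infinitely many $p$} if it vanishes over $A/\fp$ for infinitely many primes $\fp$ of $k$. This is independent of $A$. It is preserved by base change, and it passes from $V$ to subquotients of tensor constructions on $V$.

For $Y\to B$ in characteristic $p$, a superscript $(p)$ denotes base change by the Frobenius of $B$, and $\Fr:Y\to Y^{(p)}$ is the relative Frobenius. Thus $\Fr^*H^{(p)}=H^p$ for a line bundle $H$. If $Y\to B$ is smooth, Cartier's theorem \cite[\S5]{Katz70} says that $V\mapsto V^\nabla=\ker\nabla$ is an equivalence from relative connections with zero $p$-curvature to vector bundles on $Y^{(p)}$, with inverse $\Fr^*$.

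\subsection{Small pairs}

Let $\Pi$ be the fundamental group of a closed surface of genus $g$.

\begin{definition}
A pair $(\rho,L)$ consists of a finite-dimensional unitary representation $\rho$ of $\Pi$ and a nonzero subspace $L\subset H^1(\Pi,\rho)$. It is $r$-small if $\dim L+\dim\rho_1\le r^2+2$ for every irreducible summand $\rho_1$ of $\rho$.
\end{definition}

The unitary isomorphism classes of $r$-small pairs form a standard Borel space, on which $\Mod_g$ acts.

\begin{Theorem}\label{tech}
Let $0\to\cO\to F\to Q\to0$ be a non-split sequence of connections on $C$, where $Q$ is irreducible and is either trivial or of rank less than $r^2$. Suppose that the $p$-curvature of $F$ vanishes for infinitely many $p$. Then a finite-index subgroup of $\Gamma_C$ preserves a probability measure on the space of $r$-small pairs.
\end{Theorem}

\begin{Theorem}\label{hodge}
Let $\Gamma\subset\Mod_g$ be $r$-large.
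\begin{enumerate}
\item $\Gamma$ preserves no probability measure on the space of $r$-small pairs.
\item An irreducible representation of $\Pi$ of rank at most $r$ whose isomorphism class is fixed by $\Gamma$ has finite image.
\end{enumerate}
\end{Theorem}

\subsection{Curves with large monodromy}

The passage from semisimplicity to isomonodromy below is the one used in \cite{PSW}.

\begin{proof}[Proof of Theorem \ref{general}]
Let $V$ be the connection, and let $V_1,V_2$ be irreducible subquotients of it. Then $V_1^\vee\otimes V_2$ is a sum of irreducible connections $Q$. Each is trivial or has rank less than $r^2$, because if $V_1^\vee\otimes V_2$ has rank $r^2$, it equals $\End V$ and contains $\cO$.

Let $J$ be an extension of $V_2$ by $V_1$ whose $p$-curvature vanishes for infinitely many $p$. The components of its class in $\Ext^1(V_2,V_1)=\bigoplus\Ext^1(Q,\cO)$ are represented by subquotients of $J^\vee\otimes J$. They vanish by Theorems \ref{tech} and \ref{hodge}(1), so $J$ splits.

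In particular every length-two subquotient of $V$ splits. So $V$ is semisimple, and we may assume that it is irreducible. Spread it out over $B$, put $K=\Qbar(B)$, and let $\partial$ be a derivation of $K$. Base change along $1+\epsilon\partial:K\to K[\epsilon]$ gives a connection on a first-order deformation of $C_K$. This deformation is locally trivial, and the connection identifies the pullbacks under any two local trivializations. We obtain a connection on $C_K\otimes K[\epsilon]$, that is, an extension of $V$ by $V$. Its class is the derivative of the monodromy representation along $\partial$. Its $p$-curvature is locally a base change of that of $V$, so the extension splits.

The monodromy representation is therefore locally constant on $B$, up to isomorphism. Hence it is fixed by $\Gamma_C$, and Theorem \ref{hodge}(2) applies. For the last assertion, the family over $B$ itself has at least $2g\ge g+r^2+2$ moduli.
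\end{proof}

\section{Frobenius descent}

\subsection{Setup}

Keep the hypotheses of Theorem \ref{tech}. Spread out the data over a smooth affine $\Qbar$-variety of positive dimension, so that on every fiber $Q$ is irreducible and the sequence is non-split. By the Lefschetz theorem this variety contains a smooth curve over $\Qbar$ which carries its whole fundamental group.

Restrict to this curve and pass to a finite cover. We obtain a relatively minimal semistable fibration $f:X\to\Bbar$ of a smooth projective surface, with a section $S$. Let $B\subset\Bbar$ be the locus of smooth fibers. The image $\Gamma$ of $\pi_1(B)$ has finite index in $\Gamma_C$, and we shall construct a $\Gamma$-invariant measure.

We write $\omega$ for relative dualizing sheaves. We spread out all objects defined over $\Qbar$, and let $\fp$ run through the primes at which the $p$-curvature vanishes, discarding finitely many as needed. Reductions are taken over $\overline{\mathbb F}_p$. The following lemma is a version of results in \cite[\S3.1]{Shankar} and \cite[\S3]{PSW}.

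\begin{Lemma}\label{lattice}
$F$ extends to a vector bundle on $X$ with a connection $F\to F\otimes\omega$.
\end{Lemma}

\begin{proof}
Reflexive sheaves on $X$ are locally free, so it suffices to find a stable lattice at the generic point of each component of a fiber. Let $v$ be the valuation there, $t$ a uniformizer from the base, and $x$ a relative \'etale coordinate. Put $D=d/dx$, and choose a cyclic vector $e$, with $\nabla_D^me=\sum_{i<m}a_i\nabla_D^ie$.

Suppose that $\lambda=\max_i\,(-v(a_i))/(m-i)$ is positive. In the basis $t^{i\lambda}\nabla_D^ie$ we have $t^\lambda\nabla_D=t^\lambda D+A$, where $A$ is an integral companion matrix whose reduction $\overline A$ is not nilpotent. This persists modulo almost every $\fp$. Then $(t^\lambda\nabla_D)^p$ reduces to $\overline A^p\ne0$, contradicting $\nabla_D^p=\nabla_{D^p}=0$. So the $a_i$ are integral, and the cyclic basis spans a stable lattice.
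\end{proof}

\begin{Lemma}
Theorem \ref{tech} holds if $Q$ is trivial.
\end{Lemma}

\begin{proof}
The extension class is a nonzero section of $\mathcal H(N)$, where $\mathcal H=R^1f_*(\cO\to\omega)$ and $N$ is a divisor on $\Bbar$. Modulo $\fp$ it lies generically in $(R^1f_*\cO)^{(p)}$, by Cartier's theorem. This is a subbundle of $\mathcal H$, since $H^1(\ker d)$ injects into the hypercohomology on every fiber. By duality we get a nonzero map $(f_*\omega)^{(p)}\to\cO(N)$.

Suppose that $f_*\omega$ is ample. So is its twist by a rational divisor of some degree $-\epsilon<0$, and this persists modulo almost every $\fp$. Every line bundle quotient of $(f_*\omega)^{(p)}$ then has degree at least $\epsilon p$, a contradiction for large $p$.

By Fujita's decomposition \cite{CD}, $f_*\omega$ is the sum of an ample bundle and a bundle coming from a unitary local subsystem $U\subset R^1f_*\C$. So $U\ne0$, and $\Gamma$ preserves a probability measure on the lines in $U$. With the trivial character, these lines are $r$-small pairs.
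\end{proof}

From now on $Q$ is nontrivial. Put $s=\operatorname{rank}Q+2$, so that $s\le r^2+1$.

\subsection{Flagged bundles}

\begin{definition}
A flagged bundle on a smooth projective curve with a point $S$ is a semistable bundle $P$ of rank $s$ and degree $0$ with $h^0(P)\ge2$, together with a line $\Lambda\subset P|_S$ which lies in no proper subbundle of degree $0$. These conditions are imposed over an algebraically closed field.
\end{definition}

Let $P_\Lambda\subset P$ be the sheaf of sections whose value at $S$ lies in $\Lambda$. For $n>s$ and a finite cover $\pi$ with $\pi^*S=n\Sigma$, put
\begin{equation}\label{hecke}
P_\pi=\pi^*P(-\Sigma)+\pi^*P_\Lambda((s-1)\Sigma).
\end{equation}
This is the pullback of a bundle of degree zero on the orbifold curve with a point of order $n$ at $S$. That orbifold bundle is stable. Indeed, a nonzero proper subbundle $P_0\subset P$ acquires degree $\deg P_0+(s-\operatorname{rank}P_0)/n$ if it contains $\Lambda$, and $\deg P_0-\operatorname{rank}P_0/n$ otherwise. Both are negative.

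The aim of this section is the following result.

\begin{Proposition}\label{small}
There is a constant $c$ such that, for every power $n>s$ of $2$, there exist:
\begin{enumerate}
\item a finite map $B'\to\Bbar$ of smooth projective complex curves, of degree $e$;
\item a flagged bundle $(P,\Lambda)$ on the generic fiber of $X\times_{\Bbar}B'$, and a cover $\pi$ of that fiber, of degree $\delta_0$, with $\pi^*S=n\Sigma$;
\item a smooth projective surface $T\to B'$ whose generic fiber is this cover, and a vector bundle $\cP$ on $T$ extending $P_\pi$, with
\[
-2\ch_2(\cP)\le c\,\delta_0e/n^2 .
\]
\end{enumerate}
\end{Proposition}

\subsection{The construction in characteristic $p$}

Let $P=F\oplus\cO$, a bundle with connection on $X$ by Lemma \ref{lattice}. Choose a line subbundle $\Lambda\subset P|_S$ which generically lies neither in $F$ nor in $\cO\oplus\cO$. Modulo $\fp$ we have $P^\nabla|_{S^{(p)}}=P|_S$.

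\begin{Lemma}\label{flagged}
For almost all of our primes, $(P^\nabla,\Lambda)$ is a flagged bundle on the generic fiber of $X^{(p)}$.
\end{Lemma}

\begin{proof}
The following conditions spread out from characteristic zero: $Q$ has no nonzero proper subconnection of degree $\ge0$, it is nontrivial, and the sequence is non-split. So $Q^\nabla$ is stable of degree $0$ and nontrivial, and $F^\nabla$ is a non-split extension of it by $\cO$. In particular $\Hom(F^\nabla,\cO)=0$.

A proper degree $0$ subbundle of $P^\nabla$ either lies in $\cO\oplus\cO$ or surjects onto $Q^\nabla$. In the second case it is killed by a nonzero map $P^\nabla\to\cO$, so it lies in $F^\nabla$. In neither case does it contain $\Lambda$.
\end{proof}

Fix $n$. In the rest of this section, constants in $O(\cdot)$ may depend on $n$ but not on $\fp$.

\subsubsection*{A cover with few nodes}

The fundamental group of a smooth fiber minus $S$ is free, hence residually a finite $2$-group. It therefore has a characteristic finite quotient, of order $\delta_0$, in which the loop about $S$ and all vanishing cycles have order divisible by $n$.

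Choose a finite cover $B_1\to\Bbar$ over which the corresponding Galois cover is defined, and such that the normalization of $X\times_{\Bbar}B_1$ in it has reduced fibers. By purity and Abhyankar's lemma, this normalization is \'etale away from $S$ and the nodes, and is a Kummer cover along $S$. Over a node $xy=t^j$ whose vanishing cycle has order $m$, it has $\delta_0/m$ points of type $uv=t^{j/m}$.

Let $Y\to B_1$ be its minimal resolution, which is semistable, and let $\delta$ be the degree of $\pi:Y\to X$. If the fibers of $X$ have $\nu$ nodes in total, then
\begin{equation}\label{cover}
\pi^*S=n\Sigma,\qquad \Sigma^2=\delta S^2/n^2,\qquad
\#\{\text{nodes of }Y\to B_1\}\le\delta\nu/n^2 .
\end{equation}

The bundle $P_Y=\pi^*P$ has a connection with values in $\omega$. Reduce modulo $\fp$. At a node $uv=t$, the derivation $D=u\partial_u-v\partial_v$ satisfies $D^p=D$, so $\nabla_D^p=\nabla_D$. Thus $P_Y$ has a formal basis with $\nabla_De_i=k_ie_i$ and $0\le k_i<p$. The sheaf $P_Y^\nabla$ is generated there by
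\begin{equation}\label{node}
u^{p-k_i}e_i,\qquad v^{k_i}e_i\qquad(1\le i\le s).
\end{equation}

Let $P^\nabla_\Lambda\subset P^\nabla$ be the sheaf on $X^{(p)}$ of sections with value in $\Lambda$ along $S^{(p)}$. Following \eqref{hecke}, define a torsion-free sheaf on $Y^{(p)}$ by
\[
\mathcal E=P_Y^\nabla(-\Sigma^{(p)})+\bigl(\text{image of }\pi^{(p)*}P_\Lambda^\nabla\bigr)((s-1)\Sigma^{(p)}).
\]
It equals $P_Y^\nabla$ near the nodes and is locally free elsewhere.

\begin{Lemma}\label{gg}
There is a very ample line bundle $H$ on $Y$, independent of $\fp$, such that $\mathcal E\otimes H^{(p)}$ is generated by $2s+2$ sections for large $p$.
\end{Lemma}

\begin{proof}
Fix a coherent sheaf $\mathcal G$ and a very ample $H_0$, on $X$ or on $Y$. For large $p$, Serre vanishing gives $H^i(\mathcal G\otimes H_0^{p(3-i)})=0$ for $i=1,2$. By Castelnuovo--Mumford regularity, $\Fr_*\mathcal G\otimes(H_0^3)^{(p)}$ is globally generated.

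The Cartier operator $\Fr_*(P_Y\otimes\omega)\to P_Y^\nabla\otimes\omega^{(p)}$ is surjective. At a node it is given by the projector $1-\nabla_D^{p-1}$. On $X$, it maps
\[
\Fr_*(P_\Lambda\otimes\omega(S))\otimes\cO(-S^{(p)})=\Fr_*\bigl(P_\Lambda\otimes\omega((1-p)S)\bigr)
\]
onto $P_\Lambda^\nabla\otimes\omega^{(p)}$. To see this, let $z$ define $S$, and let $e$ be a horizontal local section spanning $\Lambda$ along $S$. The source is then $z^pP\,dz+\cO\, z^{p-1}e\,dz$, whose image is as claimed.

Both summands of $\mathcal E$ are therefore globally generated after a fixed twist. By \eqref{node}, $2s$ general sections generate at the nodes, and $s+2$ general sections generate elsewhere.
\end{proof}

Let $\Gr$ be the Grassmannian of rank $s$ quotients $\mathcal Q$ of $\cO^{2s+2}$. On $Y\times\Gr$ put $\cP=\mathcal Q\otimes H^{-1}$ and $\cO(1)=H\otimes\det\mathcal Q$. Let $T_\fp\subset Y^{(p)}\times\Gr$ be the closure of the graph of the rational map given by Lemma \ref{gg}. It is an integral surface, flat over the reduction of $B_1$, and $\cP$ agrees with $\mathcal E$ on its generic fiber.

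\begin{Lemma}\label{chern}
Put $c=s^2|S^2|+s\nu+1$. On $T_\fp$ we have
\[
-2\ch_2(\cP)\le(c-1)\,\delta p/n^2+O(1),\qquad c_1(\cO(1))^2=O(p).
\]
\end{Lemma}

\begin{proof}
Let $P^\flat$ be the bundle on $Y$ which equals $P_Y$ near the nodes and $\Fr^*\mathcal E$ elsewhere. Regarding $\Lambda$ as a line bundle on the base, we have in $K$-theory
\[
[P^\flat]=[P_Y(-p\Sigma)]+[\Lambda((s-1)p\Sigma)]-[\Lambda(-p\Sigma)].
\]
So $c_1(P^\flat)=c_1(P_Y)$ and $2\ch_2(P^\flat)=s(s-1)p^2\Sigma^2+O(p)$.

Blow up $Y$ above the nodes until each ideal $(u^{p-k_i},v^{k_i})$ becomes an invertible sheaf $\cO(-E_i)$. Then $-E_i^2=k_i(p-k_i)\le p^2$. The resulting surface maps to $T_\fp$ with degree $p$. By \eqref{node}, the pullback of $\cP$ has class
\[
[P^\flat]+\sum\bigl([\cO(-E_i)]-[\cO]\bigr),
\]
where the sum is over all nodes and all $i$. The first bound now follows from \eqref{cover}. The pullback of $\cO(1)$ has class $c_1(P_Y)+(s+1)pH-\sum E_i$, whose square is at most $(c_1(P_Y)+(s+1)pH)^2=O(p^2)$. This gives the second bound.
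\end{proof}

\subsection{Return to characteristic zero}

We use the following form of \cite[Theorem 2.2]{BDPP}. If a line bundle on a complex projective manifold is not pseudo-effective, then it has negative degree on a complete intersection curve of very ample divisors in some smooth modification.

\begin{proof}[Proof of Proposition \ref{small}]
The fibers of the $T_\fp$ have a fixed Hilbert polynomial. Let $\mathrm{Hilb}$ be the corresponding relative Hilbert scheme of $Y\times\Gr$ over $B_1$, spread out over $\cO_k[1/N]$, and let $q$ be the projection from its universal curve. Each $T_\fp$ defines a map $x_\fp$ from the reduction of $B_1$ to $\mathrm{Hilb}$, lying over the Frobenius of $B_1$. We use three line bundles on $\mathrm{Hilb}$.

First, let $\mathcal N$ be the pullback of a degree one bundle on $B_1$. Then $\deg x_\fp^*\mathcal N=p$.

Second, let $\mathcal L=\det Rq_*(2s[\cO]-[\cP]-[\cP^\vee])$. The virtual bundle here has $\ch_0=\ch_1=0$. By Riemann--Roch for possibly singular varieties, the degree of $\mathcal L$ on a curve is $-2\ch_2(\cP)$ evaluated on the surface above that curve.

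Third, let $\mathcal A=\det q_*\cO(j)\otimes\mathcal N^{j'}$, which is ample for $j'\gg j\gg0$. An ample, globally generated line bundle $M$ on an integral surface has $h^0(M)\le M^2+2$, by the degree bound for nondegenerate surfaces. Hence, by Lemma \ref{chern},
\[
\deg x_\fp^*\mathcal A\le h^0(T_\fp,\cO(j))+O(p)=O(p).
\]
The same lemma shows that $\mathcal M=\mathcal L^{n^2}\otimes\mathcal N^{-c\delta}$ has $\deg x_\fp^*\mathcal M\le-\delta p+O(1)$.

Let $Z\subset\mathrm{Hilb}$ be minimal among the reduced closed subschemes containing the image of $x_\fp$ for infinitely many $\fp$. It is integral, and dominates the spread-out curve $B_1$. Consider the points of $\mathrm{Hilb}$ which lie over a smooth fiber and correspond to a graph on which $\cP$ is geometrically of the form \eqref{hecke} for a flagged bundle. Flagged bundles form a bounded constructible family, so these points form a constructible set. By Lemma \ref{flagged} this set contains the generic point of each $x_\fp$. It therefore contains a dense open subset $Z^\circ$ of $Z$.

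Suppose that $\mathcal M$ is pseudo-effective on a resolution of each component of $Z_\C$. For any $a>0$, the bundle $\mathcal M^a\otimes\mathcal A$ is then big, so some power of it has a nonzero section on $Z_k$. This section spreads out, and by minimality it vanishes identically on only finitely many of the $x_\fp$ in $Z$. Thus
\[
a\deg x_\fp^*\mathcal M+\deg x_\fp^*\mathcal A\ge0
\]
for infinitely many $\fp$, which is false if $a$ is large.

By \cite{BDPP} there is therefore a smooth projective curve $B'\to Z_\C$ on which $\mathcal M$ has negative degree. It is a general complete intersection in a modification, so it meets $Z^\circ$ and dominates $B_1$. After replacing $B'$ by a finite cover, the flagged bundle at its generic point is defined over $\C(B')$. Let $T$ be a resolution of the surface above $B'$. The inequality $\deg\mathcal M<0$ gives the required bound, and $c$ is independent of $n$.
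\end{proof}

\section{Families of unitary connections}

By the Mehta--Seshadri theorem \cite{MS}, a stable orbifold bundle of degree zero on a complex curve has a flat Hermitian metric, unique up to a scalar. So a flagged bundle on $X_b$, together with an integer $n>s$, determines a unitary representation of $\pi_1(X_b\setminus S)$. We call such a representation \emph{$n$-special on $X_b$}.

\subsection{Energy}

Take the data of Proposition \ref{small}. Over a dense open subset $B'_0\subset B'$ we have a family of flagged bundles on smooth curves. By the implicit function theorem their flat metrics, suitably normalized, vary smoothly. They give a metric $h$ on $\cP$ over $B_0'$, whose curvature $\Theta$ restricts to zero on each fiber.

For a real tangent vector $v$ at $b\in B_0'$, contract $\Theta$ with any lift of $v$ and restrict to the fiber. The result is independent of the lift, and descends to a $1$-form $a_v$ on $X_b\setminus S$ with skew-Hermitian values. It is the derivative of the flat connection along $v$, so it is closed. Since $\Theta$ has type $(1,1)$, we have $a_{iv}=\pm *a_v$. So $a_v$ is harmonic.

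Define a non-negative $2$-form on $B_0'$ by $\eta(v,iv)=\|a_v\|^2_{L^2}$. It plays the role that the Betti form plays in \cite{CGHX}.

\begin{Lemma}\label{energy}
$\int_{B_0'}\eta\le c_1e/n^2$, with $c_1$ independent of $n$.
\end{Lemma}

\begin{proof}
The form $-2\ch_2(h)$ is a positive multiple of $\operatorname{tr}(\Theta\wedge\Theta)$. Only the mixed components of $\Theta$ contribute, and they are anti-self-dual. So its integral over the fibers is $c_0\delta_0\eta$, for an absolute constant $c_0>0$.

Choose a smooth metric $h_0$ on $\cP$ over all of $T$, and let $\theta$ be the fiber integral of $-2\ch_2(h_0)$. It is integrable on $B_0'$, with integral $-2\ch_2(\cP)$. The Bott--Chern formula gives
\[
c_0\delta_0\eta=\theta+dd^cM,
\]
where $M(b)$ is, up to a positive constant, Donaldson's functional of $h$ relative to $h_0$ on the fiber over $b$ \cite[\S1.2]{Don}. Flat metrics minimize this functional, so $M\le0$.

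Near a point of $B'\setminus B_0'$, let $m(t)$ be the mean of $M$ on the circle of radius $t$. As $\eta\ge0$ and $\theta$ is integrable, $tm'(t)$ has a limit in $[-\infty,\infty)$ as $t\to0$. A negative limit would force $m(t)\to+\infty$, so the limit is non-negative. Stokes' theorem now gives $c_0\delta_0\int\eta\le\int\theta$, and Proposition \ref{small} finishes the proof.
\end{proof}

\subsection{Limits of special representations}

Fix a small closed disc $\Delta\subset B$. Over it, choose a fiber coordinate $z$ centered at $S$ and valid for $|z|<2$, and take $x_0=\{z=1\}$ as base point. The groups $\pi_1(X_b\setminus S,x_0)$ for $b\in\Delta$ are identified with one free group $\Pi^\circ$, which surjects onto $\Pi$.

\begin{Lemma}\label{limit}
Let $\rho_n:\Pi^\circ\to U(s)$ be $n$-special on $X_{b_n}$, with $b_n\in\Delta$. Suppose that $\rho_n\to\rho$ along a sequence $n\to\infty$. Then $\rho$ factors through $\Pi$. Along a subsequence, there are vectors $y_n$ of norm at most $2$ such that the cocycles
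\[
\gamma\mapsto\sqrt n\,(\rho_n(\gamma)y_n-y_n)
\]
converge to a cocycle of $\Pi$ with nonzero class in $H^1(\Pi,\rho)$.
\end{Lemma}

\begin{proof}
A section of the flagged bundle is a $\rho_n$-equivariant holomorphic map $\varphi$ from the universal cover of $X_{b_n}\setminus S$ to $\C^s$. By \eqref{hecke}, near $S$ it has the form
\[
\varphi=z^{-1/n}f_0(z)+z^{(s-1)/n}f_1(z).
\]
Here $f_0$ and $f_1$ are holomorphic, with values in the two eigenspaces of the local monodromy, which are a hyperplane and its orthogonal line. The local monodromy tends to $1$, which proves the first claim.

Since $h^0\ge2$, there is a nonzero section with $f_1(0)=0$. Write it as $\varphi=z^{-1/n}x+\psi$, where $\psi=\sum a_\alpha z^\alpha$ has all exponents $\alpha\ge1/2$. Apply Green's formula to the single-valued function $|\varphi|^2$ outside $D=\{|z|<1\}$. Normalizing $|d\varphi|^2$ as $|\varphi'|^2$ times the area element, we get
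\[
\int_{X_{b_n}\setminus D}|d\varphi|^2=\frac\pi n|x|^2-\pi\sum\alpha|a_\alpha|^2=\frac\pi n|x|^2-\int_D|d\psi|^2 .
\]
If $x=0$, this forces $\varphi=0$. So we may scale to $|x|=1$.

The forms $\sqrt n\,d(z^{-1/n}x)$ tend to zero locally uniformly away from $z=0$. Hence the forms $\sqrt n\,d\varphi$ are locally bounded in $L^2$ away from $S$. A subsequence converges to a holomorphic $\rho$-valued form $\beta$ on $X_b\setminus S$, where $b=\lim b_n$. No mass escapes to $S$, because $\alpha\ge1/2$ gives $n\int_{|z|<\epsilon}|d\psi|^2\le\pi\epsilon$. So $\int|\beta|^2=\pi$.

Thus $\beta$ extends to a nonzero holomorphic form on $X_b$, and its cohomology class is nonzero. Take $y_n=\varphi(x_0)$. Then $|y_n|\to1$, and the cocycles in the statement converge to the periods of $\beta$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{tech}}

Choose free generators of $\Pi^\circ$. They identify $\Hom(\Pi^\circ,U(s))$ with $U(s)^{2g}$, and each space of cocycles $Z^1(\Pi^\circ,\rho)$ with $(\C^s)^{2g}$.

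Let $\Omega$ be the space of all $(\rho,K)$, where $K\subset Z^1(\Pi^\circ,\rho)$ is a closed set containing $0$. We give closed sets the Chabauty topology. Then $\Omega$ is compact and metrizable, and $\Aut(\Pi^\circ)$ acts on it continuously. Put
\[
K_n(\rho)=\bigl\{\gamma\mapsto\sqrt n\,(\rho(\gamma)y-y)\ :\ |y|\le2\bigr\}.
\]
The map $\rho\mapsto(\rho,K_n(\rho))$ is equivariant. The Hausdorff distance between $K_n(\rho)$ and $K_n(\rho')$ is $O(\sqrt n\,\|\rho-\rho'\|)$. Here and below, constants are independent of $n$.

For each $n$ take the data of Proposition \ref{small}. Choose uniformly at random a point $b\in\Delta$, one of the $e$ points of $B'$ above it, and a unitary frame at $x_0$. This gives a random $n$-special representation $\rho$. Let $\mu_n$ be the law of $(\rho,K_n(\rho))$, and let $\mu$ be a weak limit of a subsequence of the $\mu_n$.

Let $\ell$ be a loop in $B$ based in $\Delta$. Drag $\Delta$ around it by a smooth family of embeddings $\iota_t:\Delta\to B$, with $\iota_0$ and $\iota_1$ the inclusion. Trivialize the family of curves smoothly along $\iota_t$, respecting $S$ and a base point. This lifts the mapping class of $\ell$ to an automorphism $\ell_*$ of $\Pi^\circ$. We claim that $\ell_*$ preserves $\mu$.

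For almost every $b$, the path $\iota_t(b)$ has $e$ disjoint lifts to $B_0'$. Following them, and transporting frames along the base point, is a measure-preserving transformation of our random choices. Let $\rho'$ be the representation at the end of the lift. Along the lift, the derivative of the holonomy around a generator is bounded by the integral of $|a_v|$ over that generator. Since $a_v$ is harmonic, the mean value inequality bounds this by a constant times $\|a_v\|_{L^2}$.

The Cauchy--Schwarz inequality, Fubini's theorem and Lemma \ref{energy} now bound the expectation:
\[
\mathbb E\,\|\rho'\circ\ell_*-\rho\|^2=O\Bigl(\frac1e\int_{B_0'}\eta\Bigr)=O(n^{-2}).
\]
So $\sqrt n\,\|\rho'\circ\ell_*-\rho\|\to0$ in probability, and the claim follows.

Let $(\rho,K)$ lie in the support of $\mu$. It is a limit of points $(\rho_n,K_n(\rho_n))$ as in Lemma \ref{limit}, so $\rho$ factors through $\Pi$. The span of $K$ has dimension at most $s$. It contains all coboundaries, as one sees by using the vectors $y/\sqrt n$. These form a space of dimension $s-h$, where $h=\dim\rho^\Pi$.

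Let $L$ be the image of $\operatorname{span}(K)\cap Z^1(\Pi,\rho)$ in $H^1(\Pi,\rho)$. Then $\dim L\le h$, and $L\ne0$ by Lemma \ref{limit}. An irreducible summand $\rho_1$ of $\rho$ is trivial or has dimension at most $s-h$. Hence
\[
\dim L+\dim\rho_1\le s+1\le r^2+2.
\]
The map $(\rho,K)\mapsto(\rho,L)$ is Borel and equivariant. It carries $\mu$ to a $\Gamma$-invariant probability measure on $r$-small pairs. \qed

\section{Families with many moduli}

We now prove Theorem \ref{hodge}. We may assume that $\Gamma$ is the monodromy group of a family $X\to B$ with $d\ge\max\{2g,g+r^2+2\}$ moduli. We are free to make dominant \'etale base changes. So we assume that there is a section, and that the Kodaira--Spencer map has rank $d$ everywhere. Tildes denote universal covers.

\subsection{Invariant measures and Hodge structures}

For a unitary representation $\rho$, the decompositions $H^1(\Pi,\rho)=H_b^{1,0}\oplus H_b^{0,1}$ form a polarized complex variation of Hodge structure on $\widetilde B$. The next proof adapts Griffiths' proof of the theorem of the fixed part \cite{Gri}. Filip \cite{Filip} used invariant measures in a similar way in Teichm\"uller dynamics.

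\begin{Proposition}\label{fixed}
Suppose that $\Gamma$ preserves a probability measure $\mu$ on $r$-small pairs. Then there is an $r$-small pair $(\rho,W)$, with $\rho$ irreducible, such that $W$ is a Hodge substructure at every point of $\widetilde B$.
\end{Proposition}

\begin{proof}
We may assume that $\dim\rho$ and $l=\dim L$ are constant almost everywhere. For a pair $(\rho,L)$, let $v$ span $\bigwedge^lL\subset\bigwedge^lH^1(\Pi,\rho)$. Let $j$ be the minimum over $\widetilde B$ of $\dim(L\cap H_b^{1,0})$, and let $w$ be the component of $v$ of type $(j,l-j)$. It is nonzero exactly where the minimum is attained. There it spans the top exterior power of the Hodge substructure
\[
W_b=(L\cap H_b^{1,0})\oplus(\text{projection of $L$ to }H_b^{0,1}).
\]

Write the flat connection as $D'+D''+\theta+\theta^*$, where $D'+D''$ is the Chern connection of the Hodge bundles and $\theta$ is the Higgs field. Since $v$ is flat and $w$ is its lowest component, we have $\theta w=0$ and $D''w=0$, while $D'w$ is a component of $-\theta v$. On any holomorphic curve in $\widetilde B$, the curvature formula for Hodge bundles gives, up to a positive factor,
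\begin{equation}\label{bochner}
\Delta\log|w|^2=\frac{|D'w|^2|w|^2-|\langle D'w,w\rangle|^2}{|w|^4}+\frac{|\theta^*w|^2}{|w|^2}\ge0
\end{equation}
wherever $w\ne0$. Here $\Delta$ is the Laplacian. If equality holds, the line $\C w$ is flat along the curve.

Let $Z\to B$ be a smooth hyperbolic algebraic curve with its Poincar\'e metric, and choose a lift $\widetilde Z\to\widetilde B$. Restrict $\mu$ to the $\pi_1(Z)$-invariant set of pairs with $w\not\equiv0$ on $\widetilde Z$. By the Schwarz lemma, $\theta$ is bounded on $\widetilde Z$, uniformly in $\rho$. As $v$ is flat and $\theta$ is holomorphic, the gradients and Laplacians of $|v|^2$ and $|w|^2$ are $O(|v|^2)$.

For $\epsilon>0$, the function $u_\epsilon=\log(|w|^2+\epsilon|v|^2)$ therefore has bounded gradient and Laplacian. These do not depend on the scaling of $v$. The $\mu$-average of its gradient descends to a bounded vector field on $Z$ with bounded divergence. Since $Z$ is complete and has finite area, this divergence has integral zero:
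\[
\int_Z\int\Delta u_\epsilon\,d\mu=0.
\]
On the other hand, with $t=|w|^2/(|w|^2+\epsilon|v|^2)$,
\[
\Delta u_\epsilon\ge t\,\Delta\log|w|^2+(1-t)\,\Delta\log|v|^2 .
\]
As $\epsilon\to0$, $t$ increases to $1$ almost everywhere, and $\Delta\log|v|^2$ is bounded. It follows that \eqref{bochner} vanishes on $\widetilde Z$ for almost every pair.

Apply this to countably many lifted curves whose tangent lines are dense in the tangent bundle of $\widetilde B$. For almost every pair, $W_b$ is then constant on the connected dense open set where $w\ne0$. By continuity its value $W$ is a Hodge substructure everywhere. Finally, project $W$ to the cohomology of an irreducible summand of $\rho$ in which it has nonzero image.
\end{proof}

\subsection{Equivariant holomorphic maps}

We record an elementary bound. If $I$ is a line bundle of degree $\le0$ on a genus $g$ curve $C$, and $T_C\to I$ is nonzero, then its cokernel has length at most $2g-2$. Hence
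\begin{equation}\label{line}
\dim\ker\bigl(H^1(C,T_C)\to H^1(C,I)\bigr)\le2g-2 .
\end{equation}

Call $C$ an \emph{orbifold cover} if it has an orbifold map of degree at least two onto a compact orbifold curve of Euler characteristic $\chi\le0$.

\begin{Lemma}\label{covers}
Orbifold covers lie in countably many subvarieties of $\Mg$ of dimension at most $2g-1$. So a very general fiber of $X\to B$ is not an orbifold cover.
\end{Lemma}

\begin{proof}
Let the target have genus $h$ and $j$ cone points, so that $-\chi\ge2h-2+j/2$. By Riemann--Hurwitz, there are at most $2g-2+2\chi$ other branch points. The number of moduli is thus at most
\[
3h-3+j+(2g-2)-(4h-4+j)=2g-1-h.\qedhere
\]
\end{proof}

Let $T\subset\widetilde B$ be a connected, simply connected complex submanifold whose very general fiber is not an orbifold cover. We consider holomorphic maps $u:\widetilde{X}_T\to M$ which are nonconstant on the fibers and equivariant for a homomorphism $\Pi\to G$, in two situations.
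\begin{itemize}
\item[(E)] $M=\C^k$, and $G$ is its group of affine unitary transformations.
\item[(H)] $M$ is a period domain with group $G$, and $u$ is the period map of a polarized complex variation of Hodge structure.
\end{itemize}
In both, $G$ acts properly on $M$ by holomorphic isometries.

Let $I_t\subset u_t^*T_M$ be the image of $T_{X_T}|_{X_t}$, a sheaf on $X_t$. We have $\deg I_t\le0$. In (E) this holds because $u_t^*T_M$ is unitary. In (H), the equation $\theta\wedge\theta=0$ shows that $I_t$ is killed by the Higgs field of the endomorphism bundle, which is a semistable Higgs bundle of degree zero \cite{Sim}.

The irreducible germs of analytic curves in $M$ form a disconnected Riemann surface, to which $u_t$ lifts. Let $\cY_t$ be the image of the lift. The group $\Pi$ acts on it cocompactly, by isometries of the induced length metric. So $\cY_t$ is complete, and is therefore a whole connected component. It is not a projective line. In (H) it is hyperbolic, since horizontal curves have curvature bounded above by a negative constant \cite{Gri}.

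The next lemma is an equivariant form of an argument of Arbarello and Cornalba \cite{AC}.

\begin{Lemma}\label{AC}
Suppose that $\operatorname{rank}I_t\le k$ for all $t$, and that $d-\operatorname{codim}T>g+k-2$. Then for very general $t\in T$, the image of $\Pi$ in $\Aut(\cY_t)$ is not discrete.
\end{Lemma}

\begin{proof}
Let $N_t$ be $I_t/T_{X_t}$ modulo torsion. It has rank less than $k$ and degree at most $2g-2$. It is generated by the image of a natural map from the tangent space $T_tT$ to $H^0(N_t)$. If $N_t\ne0$, general sections give an exact sequence
\[
0\to\cO^{\operatorname{rank}N_t-1}\to N_t\to\det N_t\to0 .
\]
A line bundle of degree at most $2g-2$ has at most $g$ sections. So $h^0(N_t)\le g+k-2$.

Near a very general $t$, the kernels of $T_tT\to H^0(N_t)$ form a holomorphic subbundle. By hypothesis the Kodaira--Spencer map is nonzero on it. Integrating a vector field, we get a disc through $t$ over which the curves vary in moduli and $u$ has rank one. Over this disc the surfaces $\cY_{t'}$ share a germ, so they all equal $\cY_t$.

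If $\Pi$ acted discretely, all these curves would map onto the fixed orbifold $\cY_t/\Pi$, which has $\chi\le0$. The degree is at least two because the curves vary. Then $X_t$ would be an orbifold cover, a contradiction.
\end{proof}

Suppose that the image of $\Pi$ in $\Aut(\cY_t)$ is not discrete, and let $A$ be its closure. Let $A'$ be the closure of $\Pi$ in $A\times G$. The projection $A'\to A$ is proper, hence surjective. The map $\Lie A'\to\Lie G$ is injective, since $\cY_t\to M$ is generically an immersion. Therefore
\begin{equation}\label{lie}
0\ne\Lie A\ \text{ is a quotient of a $\Pi$-stable subalgebra of }\Lie G .
\end{equation}

\begin{Lemma}\label{euclid}
In situation (E), if the image of $\Pi$ in $\Aut(\cY_t)$ is not discrete, then the image of $u_t$ is an affine line.
\end{Lemma}

\begin{proof}
By \eqref{lie}, some affine vector field on $\C^k$ induces a nonzero holomorphic vector field on $\cY_t$. It grows at most linearly and $\cY_t$ is complete, so its flow exists for all complex times. Hence the universal cover of $\cY_t$ is $\C$.

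Let $j:\C\to\C^k$ be the resulting map. The lifts of elements of $\Pi$ are maps $z\mapsto\alpha z+\beta$ preserving the metric $|j'(z)||dz|$. We have $|\alpha|=1$, since an isometry has no attracting or repelling fixed point. By cocompactness $j'$ is bounded, and so it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}(1)]
Suppose that there is an invariant measure, and take $(\rho,W)$ from Proposition \ref{fixed}. Put $k=\dim\rho$, $a=\dim W^{1,0}$ and $a'=\dim W^{0,1}$, so that $k+a+a'\le r^2+2$. After complex conjugation we may assume that $a\ge a'$.

Suppose first that $k=a=1$, and let $\beta$ span $W_b^{1,0}$. Multiplication by $\beta$ sends the Kodaira--Spencer classes into $W_b^{0,1}$, which has dimension at most one. By \eqref{line}, $d\le2g-1$, a contradiction.

Otherwise fix $b_0$ such that $X_{b_0}$ is not an orbifold cover. If $k\ge2$, choose a nonzero class in $W_{b_0}^{1,0}$. If $k=1$, choose two independent classes there. The locus where the chosen classes have type $(1,0)$ is locally cut out by $a'$ equations in the first case, and by $2a'\le r^2+1$ equations in the second. Let $T$ be a small ball in the smooth part of a component through $b_0$. Its very general fiber is not an orbifold cover.

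Integrating the holomorphic forms which represent our classes gives a map as in (E), to $\C^k$ in the first case and to $\C^2$ in the second. Lemma \ref{AC} applies, because $d-a'\ge g+k+a$ in the first case and $d-2a'\ge g+1$ in the second. By Lemma \ref{euclid}, some $u_t$ has a line as its image. This contradicts the irreducibility of $\rho$ in the first case, and the independence of the two classes in the second.
\end{proof}

\begin{Proposition}\label{vhs}
A polarized complex variation of Hodge structure of rank at most $r$ on $X$ has unitary monodromy on the fibers.
\end{Proposition}

\begin{proof}
If not, the period map is nonconstant on every fiber. Apply Lemma \ref{AC} with $T=\widetilde B$ and $k=r^2$. For very general $b$, the hyperbolic surface $\cY_b$ has a non-discrete cocompact group $A$ of automorphisms. So $\cY_b$ is the upper half-plane.

We claim that $A=\PSL_2(\R)$. Otherwise $A$ normalizes a nonzero proper subalgebra of $\mathfrak{sl}_2(\R)$. Being cocompact, it must then fix a boundary point, say $\infty$. The form $dx/y$ is then invariant, so the pullback of the area form is exact on $X_b$. This is absurd.

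By \eqref{lie}, the adjoint of the representation $\Pi\to A=\PSL_2(\R)$ is a composition factor of $\Lie G$. So only finitely many conjugacy classes of representations $\Pi\to\PSL_2(\R)$ occur as $b$ varies. For each of them, equivariant maps to the half-plane are sections of a flat $\mathbb P^1$-bundle. They are parametrized by an open subset of a relative Douady space, which has countably many components.

By Baire's theorem, for one of these representations there is a holomorphic family $u$ of nonconstant equivariant maps to the half-plane over an open subset of $\widetilde B$. Let $I$ be the pullback of the tangent bundle of the half-plane. It has negative degree on $X_b$. The map $du$ extends $T_{X_b}\to I$ to $T_X|_{X_b}$, so the Kodaira--Spencer classes die in $H^1(X_b,I)$. By \eqref{line}, $d\le2g-2$, a contradiction.
\end{proof}

\subsection{Finiteness of invariant representations}

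Given Theorem \ref{hodge}(1) and Proposition \ref{vhs}, we can follow the strategy of Landesman and Litt \cite{LL}. We use three theorems about a smooth connected quasi-projective complex variety $X$.
\begin{enumerate}
\item[(a)] Every connected component of $\Hom(\pi_1X,\GL_m(\C))$ contains the monodromy of a polarized complex variation of Hodge structure \cite[Theorem 10.5]{Moc}.
\item[(b)] For a linear algebraic group $G$, the representations with quasi-unipotent monodromy at infinity are Zariski dense in $\Hom(\pi_1X,G)$ \cite{EK}.
\item[(c)] An irreducible representation $\sigma$ with finite determinant, quasi-unipotent monodromy at infinity and $H^1(X,\End^0\sigma)=0$ is defined over the ring of integers of a number field \cite[Theorem 1.1]{EG}.
\end{enumerate}
In our case $\pi_1X=\Pi\rtimes\pi_1B$.

\begin{Lemma}\label{rigid}
Let $\sigma:\pi_1X\to\GL_m(\C)$, with $m\le r$, have unitarizable restriction to $\Pi$. Then $H^1(\Pi,\End\sigma)^{\pi_1B}=0$. Moreover, all representations of $\pi_1X$ near $\sigma$ have the same character on $\Pi$.
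\end{Lemma}

\begin{proof}
Write $\sigma|_\Pi=\bigoplus U_i\otimes M_i$, where the $U_i$ are distinct irreducible representations and the $M_i$ are multiplicity spaces. A finite-index subgroup of $\pi_1B$ preserves each summand, and acts on it by tensor products of operators, the first of which can be taken unitary.

A nonzero invariant class gives, for some $i,j$, a nonzero map
\[
\Hom(M_i,M_j)^\vee\to H^1(\Pi,\Hom(U_i,U_j)).
\]
Let $L$ be its image. The pair $(\Hom(U_i,U_j),L)$ is fixed by the finite-index subgroup. It is $r$-small, because $\dim L\cdot\dim\Hom(U_i,U_j)\le r^2$. This contradicts Theorem \ref{hodge}(1).

Now let $\sigma_t$ be a deformation of $\sigma$ over $\C[[t]]$. Suppose that $\sigma_t\equiv(1+t^ju)\sigma$ modulo $t^{j+1}$ on $\Pi$, so that $u$ is a cocycle. For $\gamma\in\pi_1X$, the matrix $\sigma(\gamma)^{-1}\sigma_t(\gamma)$ centralizes $\sigma(\Pi)$ modulo $t^j$. It therefore equals $z(1+t^jw)$, where $z$ centralizes $\sigma(\Pi)$ and $z\equiv1$ modulo $t$. Conjugation by such a matrix changes $u$ by a coboundary.

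So the class of $u$ is invariant, hence zero, and we can remove $u$ by conjugation. By induction the character on $\Pi$ is constant along $\sigma_t$. It is thus constant on every irreducible component through $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}(2)]
Let $\rho$ be irreducible of rank $m\le r$ and fixed by $\Gamma$. By part (1), $H^1(\Pi,\C)^\Gamma=0$. So the coinvariants of $H_1(\Pi,\Z)$ are finite, and $\det\rho$ has finite order.

Schur's lemma gives a homomorphism $\pi_1B\to\mathrm{PGL}_m(\C)$. The obstruction to lifting it to $\mathrm{SL}_m(\C)$ lies in $H^2(B,\mu_m)$, and it dies after a dominant \'etale base change. So we may assume that $\rho$ extends to a representation $\sigma$ of $\pi_1X$ with finite determinant.

By (a) and Proposition \ref{vhs}, the connected component of $\sigma$ contains a representation $\sigma_0$ which is unitary on $\Pi$. The set of representations having the same character on $\Pi$ as $\sigma_0$ is closed. It is also open. Indeed, the semisimplification of any member lies in the closure of its conjugacy class. It is semisimple on the normal subgroup $\Pi$, hence unitarizable there, and Lemma \ref{rigid} applies to it. So this set contains $\sigma$, and $\rho$ is unitarizable.

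By Lemma \ref{rigid} and the inflation--restriction sequence, $H^1(X,\End^0\sigma)=0$. So the projectivization of $\sigma$ has an open conjugacy class. By (b) it is quasi-unipotent at infinity, and so is $\sigma$. By (c), $\rho$ is defined over the ring of integers of a number field.

Every Galois conjugate of $\rho$ is irreducible and fixed by $\Gamma$, hence unitarizable by the same argument. The image of $\rho$ is therefore discrete and bounded in the product over all complex embeddings. So it is finite.
\end{proof}

\section{Applications}

\subsection{Finite-index monodromy and plane curves}

\begin{proof}[Proof of Theorem \ref{main}]
A finite-index subgroup of $\Mod_g$ contains a torsion-free subgroup of finite index. This is the monodromy group of the universal family over a finite cover of $\Mg$, which has $3g-3$ moduli. The inequality $1\le r^2\le2g-5$ gives $3g-3\ge\max\{2g,g+r^2+2\}$. So $\Gamma_C$ is $r$-large, and Theorem \ref{general} applies.
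\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
Since $t$ is transcendental, $\Gamma_C$ is the monodromy group of the pencil. By Zariski's theorem, this is the monodromy group of the family of all smooth plane curves of degree $m$. Salter \cite[Theorem A]{Salter} proved that the latter has finite index in $\Mod_g$. Finally, $2g-5=(m-1)(m-2)-5\ge(m-3)^2$, so Theorem \ref{main} applies.
\end{proof}

Theorem \ref{general} also applies directly to the generic trigonal curve of genus $g\ge\max\{4,r^2+2\}$, which has $2g+1$ moduli.

\subsection{Hyperelliptic curves}

The generic hyperelliptic curve has $2g-1$ moduli. The following proposition therefore justifies the claims of sharpness made in the introduction.

\begin{Proposition}\label{sharp}
\begin{enumerate}
\item There is an absolute constant $r_0$ such that every hyperelliptic curve carries a connection of rank at most $r_0$ with infinite monodromy, whose $p$-curvature vanishes for infinitely many $p$.
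\item Suppose that for every $r$ there is a hyperelliptic curve on which Conjecture \ref{conj} holds in ranks at most $r$. Then Conjecture \ref{conj} holds in general.
\end{enumerate}
\end{Proposition}

\begin{proof}
Bogomolov and Tschinkel \cite{BT} showed that every hyperelliptic curve of genus at least two has an \'etale cover, of degree at most an absolute constant $N$, which dominates the curve $C_6:y^2=x^6-1$. Given a connection on $C_6$, pull it back to this cover and push it forward to the hyperelliptic curve. The rank is multiplied by at most $N$. Vanishing of the $p$-curvature is preserved for all large $p$, and so is infinite monodromy.

For (1), note that $C_6$ maps onto the elliptic curve $y^2=x^3-1$. The form $dx/y$ on this curve is killed by the Cartier operator for every odd prime $p\equiv2\pmod3$. So the connection
\[
d+\begin{pmatrix}0&dx/y\\0&0\end{pmatrix}
\]
has zero $p$-curvature at these primes. Its monodromy is unipotent and nontrivial, hence infinite.

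For (2), the hypothesis gives the conjecture in all ranks on $C_6$. Buonerba \cite[\S14]{Buo} proved that this implies the conjecture on every variety.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Andre} Y.~Andr\'e, Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork, in \emph{Geometric aspects of Dwork theory}, de Gruyter, 2004.
\bibitem{AC} E.~Arbarello and M.~Cornalba, Su una congettura di Petri, \emph{Comment. Math. Helv.} 56 (1981).
\bibitem{BT} F.~Bogomolov and Yu.~Tschinkel, Unramified correspondences, \emph{Contemp. Math.} 300 (2002).
\bibitem{Bost} J.-B.~Bost, Algebraic leaves of algebraic foliations over number fields, \emph{Publ. Math. IH\'ES} 93 (2001).
\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, \emph{J. Algebraic Geom.} 22 (2013).
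\bibitem{Buo} F.~Buonerba, Belyi maps with bounded ramification and universal curves, arXiv:2612.27302.
\bibitem{CGHX} S.~Cantat, Z.~Gao, P.~Habegger and J.~Xie, The geometric Bogomolov conjecture, \emph{Duke Math. J.} 170 (2021).
\bibitem{CD} F.~Catanese and M.~Dettweiler, Answer to a question by Fujita on variation of Hodge structures, \emph{Adv. Stud. Pure Math.} 74 (2017).
\bibitem{Chud} D.~V.~Chudnovsky and G.~V.~Chudnovsky, Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations, \emph{Lecture Notes in Math.} 1135 (1985).
\bibitem{Don} S.~K.~Donaldson, Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles, \emph{Proc. London Math. Soc.} 50 (1985).
\bibitem{EG} H.~Esnault and M.~Groechenig, Cohomologically rigid local systems and integrality, \emph{Selecta Math.} 24 (2018).
\bibitem{EK} H.~Esnault and M.~Kerz, Local systems with quasi-unipotent monodromy at infinity are dense, \emph{Israel J. Math.} 257 (2023).
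\bibitem{Filip} S.~Filip, Semisimplicity and rigidity of the Kontsevich--Zorich cocycle, \emph{Invent. Math.} 205 (2016).
\bibitem{Gri} P.~Griffiths, Periods of integrals on algebraic manifolds III, \emph{Publ. Math. IH\'ES} 38 (1970).
\bibitem{Katz70} N.~Katz, Nilpotent connections and the monodromy theorem, \emph{Publ. Math. IH\'ES} 39 (1970).
\bibitem{Katz72} N.~Katz, Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration), \emph{Invent. Math.} 18 (1972).
\bibitem{KS} T.~Koberda and R.~Santharoubane, Quotients of surface groups and homology of finite covers via quantum representations, \emph{Invent. Math.} 206 (2016).
\bibitem{LL} A.~Landesman and D.~Litt, Canonical representations of surface groups, \emph{Ann. of Math.} 199 (2024).
\bibitem{LawL} B.~Lawrence and D.~Litt, Representations of surface groups with universally finite mapping class group orbit, arXiv:1907.03941.
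\bibitem{MS} V.~B.~Mehta and C.~S.~Seshadri, Moduli of vector bundles on curves with parabolic structures, \emph{Math. Ann.} 248 (1980).
\bibitem{Moc} T.~Mochizuki, Kobayashi--Hitchin correspondence for tame harmonic bundles and an application, \emph{Ast\'erisque} 309 (2006).
\bibitem{PSW} A.~Patel, A.~N.~Shankar and J.~P.~Whang, The rank two $p$-curvature conjecture on generic curves, \emph{Adv. Math.} 386 (2021).
\bibitem{Salter} N.~Salter, Monodromy and vanishing cycles in toric surfaces, \emph{Invent. Math.} 216 (2019).
\bibitem{Shankar} A.~N.~Shankar, The $p$-curvature conjecture and monodromy about simple closed loops, arXiv:1610.05674; \emph{Duke Math. J.} 167 (2018).
\bibitem{Sim} C.~Simpson, Higgs bundles and local systems, \emph{Publ. Math. IH\'ES} 75 (1992).
\end{thebibliography}

\end{document}
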